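# Poisson limits and Gumbel laws for the outermost particles of Fermi gases and large positive ions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the law of the outermost particles in the ground state of a large confined system of fermions in dimension $d\ge2$. These particles are close in total variation to a Poisson point process with an explicit intensity, whose location and scale vary along the edge of the system. For the free gas, this proves the zero-temperature Gumbel laws predicted by Dean, Le Doussal, Majumdar and Schehr, and extends them to traps without symmetry. The Poisson approximation also holds for exact many-body ground states with Coulomb repulsion in dimension three. In particular, for an ion with nuclear charge $Z$ and $N\sim\lambda Z$ electrons, $0<\lambda<1$, the distance from the nucleus to the outermost electron has Gumbel fluctuations of order $Z^{-5/9}(\log Z)^{-1/3}$.

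## 1 Introduction

The size of an atom, or of a trapped cloud of fermions, is a random quantity even at zero temperature. A natural measure of it is the largest distance $r_{\max}=\max_j|x_j|$ of a particle from the centre. Classical extreme value theory does not apply, because the Pauli principle makes the positions strongly dependent. For free fermions in a one-dimensional harmonic trap, the rightmost particle follows the Tracy–Widom law. For isotropic traps in dimension $d\ge2$, Dean et al. (2017) gave a non-rigorous derivation of Gumbel laws for $r_{\max}$ and for the rightmost particle. Their prediction parallels results for rotation invariant normal random matrices (Rider 2003, Chafaï and Péché 2014).

Existing approaches to the edge of a Fermi gas rely on the Airy gas, the model with a linear potential introduced by Kohn and Mattsson (1998) and developed by Dean et al. (2016). Airy asymptotics were proved for the harmonic oscillator by Hanin et al. (2017). Deleporte and Lambert (2021) proved convergence of the edge kernel for general smooth potentials. Their estimate holds on bounded sets in edge units, with additive error $O(\hbar^{1/3})$. The outermost particle lies at a diverging distance in these units, where the density is about $\hbar^{2(d-1)/3}$. Its law therefore requires an estimate of the relative error.

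A second difficulty arises when the particles interact, since the ground state is then no longer determinantal. Thomas–Fermi theory describes the leading-order density of large atoms and ions (Lieb and Simon 1977), and Ivrii (2019a,b) obtained error bounds and pointwise upper bounds. For neutral atoms, the asymptotics of radii defined by an expected exterior charge are known in Hartree–Fock theory (Solovej 2003) and, recently, in Schrödinger theory (OpenAI 2026). These results concern expectations. To our knowledge, no limit law was known for the position of the outermost electron.

In this paper, we treat free and Coulomb fermions together. The proof does not use determinants. It shows that detecting a particle far outside the edge acts on the ground state like emptying one orbital of the Airy gas. That orbital is almost certainly occupied and carries almost no mass in the region under observation. The detection thus leaves the law of the other extreme particles unchanged, and this property characterises the Poisson process.

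Section 2 describes the models and states the Poisson approximation and the Gumbel laws. Section 3 applies them to positive ions, and Section 4 discusses their scope. All proofs are in Appendix A.

## 2 Theory

### 2.1 Notation and background

*Hamiltonians.* Fix $d\ge2$, the number $q$ of spin states, and $\kappa\in\{0,1\}$, with $\kappa=0$ unless $d=3$. The potential $V$ is a continuous function plus finitely many terms $-Z_m|x-\bar x_m|^{-1}$, with $Z_m>0$. Such nuclei are allowed only if $d=3$. We let $\hbar\to0$ along a sequence and take $\mu=\mu_\hbar\to\mu_0<\liminf_{|x|\to\infty}V(x)$. On $\mathcal H_M=\bigwedge^ML^2(\mathbb R^d;\mathbb C^q)$, define
$$H_M=\sum_{j=1}^M\big(-\hbar^2\Delta_j+V(x_j)-\mu\big)+\kappa\hbar^3\sum_{i<j}|x_i-x_j|^{-1},\qquad E_M=\inf\operatorname{spec}H_M .$$
We write $L=\log(1/\hbar)$. Constants $c,C>0$ do not depend on $\hbar$.

*States.* A normalised $\Psi\in\mathcal H_M$ defines a random point measure $X=\sum_j\delta_{x_j}$, with joint density $|\Psi|^2$ summed over spins. Put $\psi(x)=\sqrt M\,\Psi(x,\cdot)$ and $a(f)\Psi=\int\bar f\psi$. The operator $a(f)$ and its adjoint satisfy $a(f)a^*(f)+a^*(f)a(f)=\|f\|^2$, so both have norm $\|f\|$. The density matrix $\gamma_\Psi$ is defined by $\langle f,\gamma_\Psi f\rangle=\|a(f)\Psi\|^2$ and satisfies $0\le\gamma_\Psi\le1$.

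*Mean fields.* Let $D(\rho)=\iint\rho(x)\rho(x')|x-x'|^{-1}\,dx\,dx'$. For $0\le\gamma\le1$ with density $\rho_\gamma$, the Hartree energy is
$$\mathcal E(\gamma)=\operatorname{tr}(-\hbar^2\Delta+V-\mu)\gamma+\tfrac12\kappa\hbar^3D(\rho_\gamma).$$
Let $\gamma_H$ be a minimiser and $\rho_H$ its density. The Hartree and Thomas–Fermi potentials are
$$U=V-\mu+\kappa\hbar^3\rho_H*|x|^{-1},\qquad U_0=V-\mu_0+\kappa\rho_0*|x|^{-1},$$
where, for $\kappa=1$, $\rho_0$ solves $\rho_0=q(6\pi^2)^{-1}(U_0)_-^{3/2}$. For the free gas, $U=V-\mu$.

### 2.2 The edge and its normalisation

The following proposition is of a standard type; see Lieb and Simon (1977) and Cárdenas and Lafleche (2025). Appendix A.1 proves the form that we need.

**Proposition 1.** *Let $\kappa=1$. The densities $\rho_H$ and $\rho_0$ exist and are unique, $\hbar^3\operatorname{tr}\gamma_H\to\int\rho_0$, and $U-U_0\to0$ locally uniformly. For every $\alpha<1$, the function $U-V$ is bounded in $C^{1,\alpha}$ on compact sets containing no nucleus.*

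**Assumption 1.** *The edge $\Gamma=\{U_0=0\}$ is non-empty, $V$ is $C^{1,\alpha}$ near $\Gamma$ for some $\alpha\in(0,1)$, and $\nabla U_0\ne0$ on $\Gamma$.*

**Assumption 2.** *$\Psi$ is a normalised eigenvector of $H_N$ with eigenvalue $E_N$, and one of the following holds:*

*(a) $E_N=\min_ME_M$;*

*(b) $d=3$, $\kappa=1$, $V=-|x|^{-1}$, $\hbar^3N\to\lambda\in(0,1)$, and $\mu$ is chosen so that $\operatorname{tr}\gamma_H=N$.*

Case (a) describes a system at chemical potential $\mu$. When $\kappa=0$, it covers every ground state of $N$ fermions, degenerate or not, on taking $\mu$ to be the $N$th one-particle level. Case (b) describes an ion with a prescribed number of electrons.

Fix a small neighbourhood $\mathcal U$ of $\Gamma$. Put $g=|\nabla U|$ on $\mathcal U$, where it is bounded above and below, and $g=1$ elsewhere. Define
$$s(x)=\frac{U(x)}{\{\hbar g(x)\}^{2/3}},\qquad F(s)=(8\pi)^{-(d+1)/2}s^{-(d+3)/4}e^{-\frac43s^{3/2}},$$
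and
$$\Lambda(dx)=q\,\hbar^{-2d/3}g(x)^{d/3}F(s(x))\,\mathbf 1\{x\in\mathcal U,\ s(x)\ge1\}\,dx. \tag{1}$$
Thus $s(x)$ measures the excess beyond the edge in units of the local length $\hbar^{2/3}g^{-1/3}$. The function $F$ is the tail of the Airy gas density (Dean et al. 2016).

### 2.3 Approximation by a Poisson point process

For $B\subset\mathbb R^d$, let $B^+$ be its $\hbar^{2/3}$-neighbourhood.

**Theorem 1.** *Suppose that Assumptions 1 and 2 hold. Let $B=B_\hbar$ be Borel sets with $\inf_Bs\to\infty$, $\Lambda(B)=O(1)$ and $\Lambda(B^+)\le\hbar^{-o(1)}$. Then $\mathbb E X(B)-\Lambda(B)\to0$, and the total variation distance between $X|_B$ and the Poisson point process with intensity $\Lambda|_B$ tends to zero.*

The proof occupies Appendices A.2–A.5. To describe the most extreme particles, let $\sigma$ denote surface measure and let $s_\hbar$ solve
$$q\,\hbar^{-2(d-1)/3}\,\frac{F(s_\hbar)}{2\sqrt{s_\hbar}}\int_{\{U=0\}}g^{(d-1)/3}\,d\sigma=1. \tag{2}$$
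Then $s_\hbar\sim\{(d-1)L/2\}^{2/3}$.

**Corollary 1.** *Under Assumptions 1 and 2, put $z_j=2\sqrt{s_\hbar}\{s(x_j)-s_\hbar\}$. For every $z_0\in\mathbb R$, the point measure $\sum_{j:z_j>z_0}\delta_{(z_j,x_j)}$ converges in distribution to the Poisson point process on $(z_0,\infty)\times\Gamma$ with intensity $e^{-z}\,dz\,\nu(dx)$. Here $\nu$ is the probability measure proportional to $|\nabla U_0|^{(d-1)/3}\,d\sigma$.*

**Remark 1.** The law $\nu$ can be changed by shifting the threshold along the edge, as in Papastathopoulos et al. (2023, Remark 1). Let $\nu'$ be a probability measure on $\Gamma$ such that $d\nu/d\nu'$ is positive and continuous, and extend this function continuously off $\Gamma$. Subtracting $\log(d\nu/d\nu')(x_j)$ from $z_j$ gives the limit intensity $e^{-z}\,dz\,\nu'(dx)$.

### 2.4 Gumbel laws

**Corollary 2.** *Under Assumptions 1 and 2, suppose that $V$ is radial and $\Gamma$ is a single sphere. Let $R$ be the radius at which $U$ vanishes, and put $\ell=\hbar^{2/3}U'(R)^{-1/3}$. Then*
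$$\mathbb P\Big\{r_{\max}\le R+\ell\Big(s_\hbar+\frac{z}{2\sqrt{s_\hbar}}\Big)\Big\}\to\exp(-e^{-z}),\qquad z\in\mathbb R.$$

For the free harmonic trap, these constants agree with those of Dean et al. (2017). The next result covers the rightmost particle, $\varphi(x)=x_1$, and the farthest particle in an anisotropic trap, $\varphi(x)=|x|$.

**Corollary 3.** *Under Assumptions 1 and 2, let $\kappa=0$, let $\mu$ be constant, and let $\varphi$ be continuous. Suppose that $V$ and $\varphi$ are $C^2$ near $\Gamma$. Suppose that $\varphi^*=\max_{\{V\le\mu\}}\varphi$ is attained only at finitely many points $y_i\in\Gamma$, where $\nabla\varphi\neq0$ and the Hessian $-\mathsf Q_i$ of $\varphi|_\Gamma$ is negative definite. Put $\beta_i=|\nabla\varphi(y_i)|\,g(y_i)^{-1/3}$ and $\beta=\max_i\beta_i$, and let $t=t_\hbar$ solve*
$$q\,\hbar^{-(d-1)/3}\Big(\frac{\pi\beta}{\sqrt t}\Big)^{(d-1)/2}\frac{F(t)}{2\sqrt t}\sum_{i:\beta_i=\beta}\frac{g(y_i)^{(d-1)/3}}{\sqrt{\det\mathsf Q_i}}=1. \tag{3}$$
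*Then*
$$\mathbb P\Big\{\max_j\varphi(x_j)\le\varphi^*+\beta\hbar^{2/3}\Big(t+\frac{z}{2\sqrt t}\Big)\Big\}\to\exp(-e^{-z}),\qquad z\in\mathbb R.$$

The three corollaries are proved in Appendix A.6.

## 3 The radius of a large positive ion

Consider $N<Z$ electrons with two spin states and Hamiltonian
$$\sum_{j=1}^N\Big(-\Delta_j-\frac Z{|x_j|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}. \tag{4}$$
Let $U_Z$ be the radial self-consistent potential of the Hartree atom with $N$ electrons, minus its chemical potential. Let $R_Z$ be the zero of $U_Z$, put $\ell_Z=U_Z'(R_Z)^{-1/3}$, and define $s_Z$ by
$$(R_Z/\ell_Z)^2\,s_Z^{-2}\,e^{-\frac43s_Z^{3/2}}=16\pi .$$
Write $R_\lambda$ for the radius of the Thomas–Fermi ion with unit nuclear charge and electron mass $\lambda$.

**Theorem 2.** *Let $Z\to\infty$ and $N/Z\to\lambda\in(0,1)$, and take any normalised ground states of (4). Put $b_Z=R_Z+\ell_Zs_Z$ and $a_Z=\ell_Z/(2\sqrt{s_Z})$. Then*
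$$\mathbb P\big(r_{\max}\le b_Z+a_Zz\big)\to\exp(-e^{-z}),\qquad z\in\mathbb R,$$
*and*
$$b_Z\sim R_\lambda Z^{-1/3},\qquad a_Z\sim\frac12\Big\{\frac{3R_\lambda^2}{(1-\lambda)\log Z}\Big\}^{1/3}Z^{-5/9}.$$
*Moreover, the points $\big((|x_j|-b_Z)/a_Z,\ x_j/|x_j|\big)$ converge in distribution to the Poisson point process whose intensity is $e^{-z}\,dz$ times the uniform law on the sphere.*

The theorem is deduced in Appendix A.6. The limiting directions are uniform even if the chosen ground states are not rotation invariant.

## 4 Discussion

The Coulomb interaction enters the limit laws only through the mean field. This is because the electrostatic potential fluctuates by $O(\hbar^{7/10})$, in the sense of Lemma 2 below, whereas the energy scale of the edge is $\hbar^{2/3}$.

The centring uses the Hartree potential. We do not show that it can be replaced by the Thomas–Fermi potential at the precision of the fluctuations. Neutral atoms are outside our setting, since their Thomas–Fermi density has no edge. We also do not treat the predictions of Dean et al. (2017) at positive temperature.

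## Appendix A: Proofs

We write $A_1\prec A_2$ if $A_1\le\hbar^{-o(1)}A_2$, uniformly in the parameters. A quantity is *negligible* if it is $O(\hbar^k)$ for every $k$. We use the following known results; for the first three, see Frank et al. (2022).

- **Hardy's inequality.** In $\mathbb R^3$, $\||x-x'|^{-1}f\|\le2\|\nabla f\|$.
- **Lieb–Thirring inequality.** If $0\le\gamma\le1$, then $\operatorname{tr}(-\Delta\gamma)\ge c\int\rho_\gamma^{1+2/d}$.
- **Weyl's law.** If $v_-\in L^{5/2}(\mathbb R^3)$ and $v_+\in L^1_{\rm loc}$, then $\hbar^3\operatorname{tr}(-\hbar^2\Delta+v)_-\to q(15\pi^2)^{-1}\int v_-^{5/2}$.
- **Lieb and Oxford (1981).** In any state $\Phi$ on $\mathbb R^3$, $\langle\sum_{i<j}|x_i-x_j|^{-1}\rangle_\Phi\ge\frac12D(\rho_\Phi)-C\int\rho_\Phi^{4/3}$.
- **Lieb (1981).** If $0\le\gamma\le1$ and $\operatorname{tr}\gamma=M$, then $E_M\le\mathcal E(\gamma)$.

### A.1 The Hartree potential

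Put $T(\gamma)=\operatorname{tr}(-\hbar^2\Delta\gamma)$. For small $c$, the negative part of $V-\mu-c$ is bounded in $L^{1+d/2}$. The Lieb–Thirring inequality therefore gives
$$\operatorname{tr}(-\hbar^2\Delta+V-\mu)\gamma\ge\tfrac12T(\gamma)+c\operatorname{tr}\gamma-C\hbar^{-d}. \tag{A.1}$$
Hence any state of energy at most $C$ has particle number and kinetic energy $O(\hbar^{-d})$.

**Lemma 1.** *Let $0\le\gamma\le1$ have density $\rho$. Let $R_0\ge2$, $k\ge3d/2$ and $\operatorname{tr}\gamma\le bR_0^k$. Suppose that*
$$\operatorname{tr}(-\Delta f\gamma f)\le\int\{|\nabla f|^2+b(1+|y|)f^2\}\rho\,dy+b$$
*for every Lipschitz $f$ with $0\le f\le1$ and support in $\{|y|\le R_0\}$. Then $n(R):=\int_{|y|\le R}\rho\le C(b,k)R^k$ for all $R\ge1$.*

*Proof.* The bound is immediate for $R>R_0/2$. For smaller $R$, take $f=1$ on $\{|y|\le R\}$ and $f=0$ outside $\{|y|\le2R\}$. The Lieb–Thirring and Hölder inequalities give $n(R)^{1+2/d}\le CR^3\{n(2R)+1\}$. Since $k+3\le k(1+2/d)$, the claim follows by downward induction on dyadic scales. ∎

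*Proof of Proposition 1.* The functional $\mathcal E$ is convex, lower semicontinuous, and coercive by (A.1). It thus has a minimiser, whose density is unique because $D$ is strictly convex. Put $\mathfrak h=-\hbar^2\Delta+U$. The first-order condition is $\mathbf 1(\mathfrak h<0)\le\gamma_H\le\mathbf 1(\mathfrak h\le0)$, and
$$\begin{aligned}\mathcal E(\gamma)-\mathcal E(\gamma_H)&=\operatorname{tr}\mathfrak h(\gamma-\gamma_H)+\tfrac12\hbar^3D(\rho_\gamma-\rho_H),\\ \operatorname{tr}\mathfrak h(\gamma-\gamma_H)&=\operatorname{tr}\mathfrak h_+\gamma+\operatorname{tr}\mathfrak h_-(1-\gamma)\ge0.\end{aligned} \tag{A.2}$$

Since $\mathcal E(\gamma_H)\le0$, the densities $\hbar^3\rho_H$ are bounded in $L^1\cap L^{5/3}$. Their Coulomb potentials are then bounded and equicontinuous. Along a subsequence, $\hbar^3\rho_H$ has a weak limit $\rho$, and $U$ converges locally uniformly to $\tilde U=V-\mu_0+\rho*|x|^{-1}$.

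Let $f$ be bounded and continuous and let $|t|$ be small. Apply Weyl's law to $U+tf$, which is at least $c$ outside a fixed ball. The function $t\mapsto\operatorname{tr}(\mathfrak h+tf)_-$ is convex, so we may differentiate its limit at $t=0$. This gives $\hbar^3\int f\rho_H\to q(6\pi^2)^{-1}\int f\tilde U_-^{3/2}$. Hence $\rho$ solves the Thomas–Fermi equation and the masses converge. Two solutions satisfy $D(\rho_1-\rho_2)=\int(\tilde U_1-\tilde U_2)(\rho_1-\rho_2)\le0$, so the solution is unique.

Finally, let $0\le\zeta\le1$ be supported in a fixed compact set, and let $\rho_\zeta$ be the density of $\mathbf 1(\mathfrak h-\zeta\le0)$. This projection has trace $O(\hbar^{-3})$, by (A.1) for $V-\zeta$. Rescale lengths by $\hbar$ around a point at a fixed distance from the nuclei. The eigenvalue equations give the hypothesis of Lemma 1 with $R_0=c/\hbar$, and they also give $\Delta\rho_\zeta\ge-C\rho_\zeta$. Lemma 1 and the mean value inequality yield, in the original units,
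$$\rho_\zeta\le C\hbar^{-3}\quad\text{on compact sets containing no nucleus.} \tag{A.3}$$
Taking $\zeta=0$ bounds $\hbar^3\rho_H$ locally, and the $C^{1,\alpha}$ bound follows. ∎

### A.2 Fluctuations of the electrostatic potential

For a configuration $Y$, put
$$w(x;Y)=\kappa\hbar^3\Big\{\sum_{x'\in Y}|x-x'|^{-1}-(\rho_H*|\cdot|^{-1})(x)\Big\}.$$
We write $w(x)$ for multiplication by $w(x;\cdot)$. Let $\Psi$ be a ground state of $H_M$. Following Hoffmann-Ostenhof and Hoffmann-Ostenhof (1977), we read the Schrödinger equation as an equation for the vector-valued function $\psi$:
$$\{\mathfrak h+w(x)+H_{M-1}-E_M\}\psi(x)=0. \tag{A.4}$$
For $f\in H^2$ with compact support away from the nuclei, we have
$$\begin{aligned}(H_{M-1}-E_M)a(f)\Psi&=-a(\mathfrak hf)\Psi-\mathcal R(f),\\ (H_{M+1}-E_M)a^*(f)\Psi&=a^*(\mathfrak hf)\Psi+\mathcal R^+(f),\end{aligned} \tag{A.5}$$
where
$$\mathcal R(f)=\int\bar f\,w\,\psi\,dx,\qquad \mathcal R^+(f)=\frac1{\sqrt{M+1}}\sum_{j=0}^M(-1)^jf(x_j)\,w(x_j;\hat X_j)\,\Psi(\hat X_j).$$
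Here $\hat X_j$ is $(x_0,\dots,x_M)$ with $x_j$ omitted.

Fix a compact set $\Omega$ containing no nucleus. Call $Y$ *good* if $w(\cdot;Y)\ge-C\hbar^{7/10}$ on $\Omega$ and
$$\|\mathbf 1_\Omega w(\cdot;Y)f\|\le C\hbar^{7/10}(\|f\|+\|\hbar\nabla f\|),\qquad f\in H^1. \tag{A.6}$$
Otherwise call $Y$ *bad*. Any configuration of $O(\hbar^{-3})$ points satisfies both bounds with $\hbar^{-C}$ in place of $C\hbar^{7/10}$, by Hardy's inequality. If $\kappa=0$, every configuration is good.

**Lemma 2.** *Let $\kappa=1$, and let $\Psi$ be a ground state of $H_M$ with $E_M\le\mathcal E(\gamma_H)+C$. With probability at least $1-\exp(-\hbar^{-1/2})$, the configuration $X$ is good and remains good when any one point is deleted. Moreover,*
$$\|\mathbf 1_{\rm bad}\psi\|_{H^1(\Omega)}\le\exp(-\hbar^{-1/3}),\qquad \operatorname{tr}\mathfrak h(\gamma_\Psi-\gamma_H)\le C\hbar^{-1}.$$

*Proof. An energy inequality.* Let $\Phi\in\mathcal H_M$ be normalised. The Cauchy–Schwarz and Lieb–Thirring inequalities give
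$$\hbar^3\int\rho_\Phi^{4/3}\le C\hbar^{1/2}T(\gamma_\Phi)^{1/2}\le C\hbar^{-1}+\hbar^2T(\gamma_\Phi).$$
By (A.1), $T(\gamma_\Phi)\le2\langle H_M-E_M\rangle_\Phi+C\hbar^{-3}$. The Lieb–Oxford inequality and (A.2) now give
$$\operatorname{tr}\mathfrak h(\gamma_\Phi-\gamma_H)+\tfrac12\hbar^3D(\rho_\Phi-\rho_H)\le2\langle H_M-E_M\rangle_\Phi+C\hbar^{-1}. \tag{A.7}$$
Taking $\Phi=\Psi$ proves the last assertion. Ivrii (2019a,b) uses inequalities of this kind to bound expectations. We turn (A.7) into a tail bound.

*Concentration.* Let $G$ be a bounded, symmetric, Lipschitz function of the positions. Suppose that $\hbar|\nabla G|\le b$ and that $G\le2(H_M-E_M)+m$ as quadratic forms. Testing on $e^{\theta G}\Psi$ gives
$$\mathbb E\,Ge^{2\theta G}\le(m+2\theta^2b^2)\,\mathbb E\,e^{2\theta G}.$$
Integrating over $0\le\theta\le\sqrt m/b$, as in Herbst's argument, and applying Markov's inequality gives
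$$\mathbb P(G>4m)\le\exp(-2m^{3/2}/b). \tag{A.8}$$

*Two linear statistics.* Put $r=\hbar^{3/5}$. For $x\in\Omega$, let
$$v_x=\max(|x-\cdot|,r)^{-1},\qquad S_x=\sum_jv_x(x_j)-\int v_x\rho_H .$$
The function $v_x$ is the potential of a charged sphere of Coulomb energy $1/r$. Hence $r\langle S_x\rangle_\Phi^2\le D(\rho_\Phi-\rho_H)$. By (A.7), we may apply (A.8) to $G=\pm\hbar\sqrt r\,S_x$, with $m=C\hbar^{-1}$ and $b=C\hbar^{-2/5}$.

Next let $0\le\zeta\le1$ equal $1$ within distance $3r$ of $x$ and vanish beyond distance $4r$, with $|\nabla\zeta|\le C/r$. The projection $\mathbf 1(\mathfrak h-\zeta\le0)$ minimises $\operatorname{tr}(\mathfrak h-\zeta)\gamma$. Together with (A.3), this gives
$$\int\zeta\rho_\Phi\le\operatorname{tr}\mathfrak h(\gamma_\Phi-\gamma_H)+\int\zeta\rho_\zeta\le\operatorname{tr}\mathfrak h(\gamma_\Phi-\gamma_H)+C\hbar^{-6/5}.$$
So (A.8) applies to $G=\sum_j\zeta(x_j)$, with $m=C\hbar^{-6/5}$ and $b=C\hbar^{-11/10}$.

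Take a union bound over a net in $\Omega$ of mesh $\hbar^5$. With the stated probability, for all $x\in\Omega$,
$$\hbar^3|S_x|\le C\hbar^{7/10},\qquad \#\{j:|x_j-x|<2r\}\le n:=C\hbar^{-6/5}.$$
Deleting a point changes $\hbar^3S_x$ by at most $\hbar^3/r$, so both bounds survive.

*Conclusion.* By (A.3), $w(x;X)$ equals $\hbar^3S_x+O(r^2)$ plus a term between $0$ and $\hbar^3\sum_{|x_j-x|<r}|x-x_j|^{-1}$. This proves the lower bound on $w$. Cover $\Omega$ by balls of radius $r$, centred in $\Omega$, whose doubles have bounded overlap. Apply Hardy's inequality with a cutoff on each ball. The last term, multiplied by $f$, then has norm at most
$$C\hbar^3n(\|\nabla f\|+r^{-1}\|f\|)\le C\hbar^{4/5}(\|\hbar\nabla f\|+\|f\|).$$
This proves (A.6).

It follows that $\|\mathbf 1_{\rm bad}\psi\|^2\le M\exp(-\hbar^{-1/2})$. Let $\chi$ be a fixed cutoff equal to $1$ on $\Omega$ and supported away from the nuclei. By (A.4) and Hardy's inequality, $(-\hbar^2\Delta+H_{M-1}-E_{M-1})\chi\psi$ has norm at most $\hbar^{-C}$. The operators $-\hbar^2\Delta$ and $H_{M-1}-E_{M-1}$ commute and are nonnegative, so $\|\Delta(\chi\psi)\|\le\hbar^{-C}$. The $H^1$ bound follows from $\|\mathbf 1_{\rm bad}\nabla(\chi\psi)\|^2\le\|\mathbf 1_{\rm bad}\chi\psi\|\,\|\Delta(\chi\psi)\|$. ∎

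### A.3 Adding and removing one particle

**Lemma 3.** *Under Assumption 2, we have $E_N\le\mathcal E(\gamma_H)$ and $E_{N\pm1}\ge E_N-C\hbar^{7/10}$. In case (b), $\mu$ exists and converges to a negative limit, and Assumption 1 holds.*

*Proof.* In case (a), the second bound is trivial. For the first, occupy the eigenfunctions of $\gamma_H$ independently, with probabilities equal to the eigenvalues. The resulting random Slater determinant has mean energy at most $\mathcal E(\gamma_H)$, since the exchange energy is nonpositive.

Consider case (b). The Hartree atom with $N<\hbar^{-3}$ electrons has a minimiser (Solovej 1991). By convexity, it minimises $\mathcal E$ when $\mu$ is its Lagrange multiplier. The Thomas–Fermi density is radial, and its mass is a continuous increasing bijection from $\mu_0\in(-\infty,0)$ onto $(0,1)$ (Lieb and Simon 1977). Since $\operatorname{tr}\gamma_H$ is nondecreasing in $\mu$, Proposition 1 shows that $\mu$ converges to the value $\mu_0$ of mass $\lambda$. Newton's theorem gives $U_0'(t)\ge(1-\lambda)/t^2$, with equality for $t\ge R_\lambda$. Hence Assumption 1 holds and $\Gamma$ is the sphere of radius $R_\lambda$.

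Lieb's principle gives $E_N\le\mathcal E(\gamma_H)$. Applied to $(1-1/N)\gamma_H$, it gives $E_{N-1}\le\mathcal E(\gamma_H)+C$. Sending one electron to infinity gives $E_{N+1}\le E_N-\mu$. Positive ions have ground states (Zhislin 1960), so Lemma 2 applies for $M=N\pm1$. Put $\epsilon=\hbar^{7/10}$. It suffices to show that $E_{M\pm1}\le E_M+C\epsilon$ for these $M$. In the rest of this proof, $\Psi$ is a ground state of $H_M$.

*Trial orbitals.* Choose a spherical shell $\Omega$ on which $U\le-c$, and a smooth radial cutoff $\chi$ supported in it, with $\int\chi(t)^2dt=1$. For $l\le c'/\hbar$, with $c'$ small, and a fixed spin, put
$$f(x)=\frac{\chi(|x|)}{|x|}\exp\Big\{\frac i\hbar\int^{|x|}p_l(t)\,dt\Big\}Y_{lm}\Big(\frac x{|x|}\Big),\qquad p_l(t)^2=\pm\epsilon-U(t)-\frac{\hbar^2l(l+1)}{t^2}.$$
For each sign, these are at least $c\hbar^{-2}$ orthonormal functions. They satisfy
$$\|(\mathfrak h\mp\epsilon)f\|\le C\hbar,\qquad\|\hbar\nabla f\|\le C,\qquad\|f\|_\infty^2\le C\hbar^{-1}.$$
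Up to an error $o(1)$ in norm, they lie in the spectral subspace $\{\pm\mathfrak h\ge\epsilon/2\}$. By Lemma 2 and (A.2), $\gamma_\Psi$ has trace $O(\hbar^{-1}/\epsilon)=o(\hbar^{-2})$ on $\{\mathfrak h\ge\epsilon/2\}$. The same holds for $1-\gamma_\Psi$ on $\{\mathfrak h\le-\epsilon/2\}$. Hence some $f$ with the upper sign has $\|a^*(f)\Psi\|\to1$, and some $f$ with the lower sign has $\|a(f)\Psi\|\to1$.

*The remainders.* By (A.5), it remains to prove $\|\mathcal R(f)\|+\|\mathcal R^+(f)\|\le C\epsilon$. Put $\mathsf c=\hbar^3|x-x'|^{-1}$, and let integrals include spin sums. Expanding the square in the definition of $\mathcal R^+$ gives
$$\|\mathcal R^+(f)\|^2=\mathbb E\|w(\cdot;X)f\|^2-\iint\bar f(x)f(x')\big\langle(w(x)+\mathsf c)\psi(x'),(w(x')+\mathsf c)\psi(x)\big\rangle\,dx\,dx'.$$
The part of the double integral that does not contain $\mathsf c$ equals $\|\mathcal R(f)\|^2$. The part linear in $\mathsf c$ equals
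$$2\operatorname{Re}\int\bar f(x)\big\langle a(f_x)\Psi,w(x)\psi(x)\big\rangle\,dx,\qquad f_x=\hbar^3|x-\cdot|^{-1}f.$$
Splitting the integral for $\|f_x\|^2$ at distance $\hbar^{1/3}$ from $x$ gives $m:=\sup_x\|f_x\|\le C\hbar^{8/3}$. The part quadratic in $\mathsf c$ is at most $Mm^2$ in modulus. Therefore, by Lemma 2,
$$\begin{aligned}\|\mathcal R(f)\|^2+\|\mathcal R^+(f)\|^2&\le\mathbb E\|w(\cdot;X)f\|^2+2m\|\mathbf 1_\Omega w\psi\|+Mm^2\\&\le C\big(\epsilon^2+\hbar^{8/3}\epsilon\,\hbar^{-3/2}+\hbar^{7/3}\big)\le C\epsilon^2 .\qquad∎\end{aligned}$$

### A.4 Comparison with the Airy gas

From now on, $\Psi$ is the state in Assumption 2. We take $\Omega$ to be a large ball with small balls around the nuclei removed. Then $U<0$ near the nuclei, and $V-\mu\ge c$ outside the large ball. The next two lemmas use the weighted estimates of Agmon (1982).

**Lemma 4.** *Let $u=K\hbar^{2/3}L^{2/3}$. If $K$ is large, then $\mathbb EX\{U\ge u\}\to0$ and $\Lambda\{U\ge u\}\to0$.*

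*Proof.* The claim for $\Lambda$ is clear from (1). Put $\bar U=\min(U_+,u)$, $\phi=c_1\bar U^{3/2}/\hbar$ and $f=e^\phi-1$. Choose $c_1$, independently of $K$, so that $\hbar^2|\nabla\phi|^2\le\bar U/2$. Test (A.4) against $f^2\psi$. Since $f\le\hbar^{-C}$, Lemmas 2 and 3 show that
$$\int\big\{(\bar U-\hbar^{2/3})f^2-\tfrac12\bar Ue^{2\phi}\big\}\|\psi\|^2\,dx$$
is at most a negligible quantity. The expression in braces is at least $\bar Ue^{2\phi}/4$ where $\bar U\ge C\hbar^{2/3}$. It is at least $-C\hbar^{2/3}$ elsewhere. Hence $\mathbb EX\{U\ge u\}\le CN\exp(-2c_1K^{3/2}L)$ up to a negligible term. ∎

*Edge units.* Take a point $x^*$ with $U(x^*)\le u$ and $s(x^*)\to\infty$. All estimates below are uniform in such points, given a diverging lower bound on $s(x^*)$. Let $x_0$ be a nearest point to $x^*$ on $\{U=0\}$. Write $x=x_0+\ell Oy$, where $\ell=\hbar^{2/3}g(x_0)^{-1/3}$ and the rotation $O$ sends $e_1$ to the direction of $\nabla U(x_0)$. Divide energies by $\{\hbar g(x_0)\}^{2/3}$.

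The point $x^*$ becomes $\tau^2e_1$, with $1\ll\tau\le CL^{1/3}$. The ball of radius $\hbar^{2/3}$ around it becomes a ball $Q$ of bounded radius. We fix one spin component of $\psi$, multiply it by $\ell^{d/2}$, and put $\rho=\|\psi\|^2$.

Set $\delta=\hbar^{\alpha/40}$ and $R_0=1/\delta$. By Taylor's formula, the rescaled $U$ equals $y_1+o(\delta)$ for $|y|\le R_0$. On this ball, (A.4) reads
$$(h+W+A)\psi=0,\qquad h=-\Delta+y_1. \tag{A.9}$$
Here $A$ is the rescaled $H_{N-1}-E_N$, and $W$ is the rescaled $U+w$ minus $y_1$. Since $\hbar^{7/10-2/3}=o(\delta)$, Lemma 3 gives $A\ge-\delta$. For good configurations, $W\ge-\delta$ and $\|Wf\|\le\delta\|f\|_{H^1}$ on the ball.

Put $\varrho=L^8$ and $m_\theta(y)=\exp(\theta y_1-\theta^3/3)$. Note that $s(x)=y_1+O(\delta)$ for $|y|\le\varrho$.

**Lemma 5.** *Uniformly for $0\le\theta\le\tau$, we have $\|m_\theta\psi\|_{H^1(|y|<\varrho)}\prec1$.*

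*Proof.* Let $f$ be real and Lipschitz, supported in $\{|y|\le R_0\}$, with $|f|\le e^{\varrho^{3/2}}$. Testing (A.9) against $f^2\psi$ gives
$$\|\nabla(f\psi)\|^2\le\int\{|\nabla f|^2+(1-y_1)f^2\}\rho\,dy+o(1).$$
The error comes from bad configurations and is controlled by Lemma 2. Lemma 1 now gives $\int_{|y|\le R}\rho\le CR^k$ for all $R\ge1$, with a fixed $k$. Next take
$$f=\min\{1,(R_0-|y|)_+\}\exp\Big\{\tfrac23\big(\min(y_1,\varrho)-3\big)_+^{3/2}-|y|/\varrho\Big\}.$$
For $|y|<R_0-1$, we have $|\nabla f|^2\le\{(y_1-3)_++1\}f^2$. On the remaining shell, $f$ and $\nabla f$ are negligible. Thus
$$\|f\psi\|_{H^1}^2\le\int(3+|y|)e^{-2|y|/\varrho}\rho\,dy+o(1)\prec1 .$$
Young's inequality gives $m_\theta\le e^{3\theta+1}f$ for $|y|\le\varrho$. The logarithmic gradients of $m_\theta$ and $f$ are at most powers of $L$ there, and the claim follows. ∎

*The linear potential.* For $\operatorname{Re}z>0$, the kernel of $e^{-zh}$ is (Avron and Herbst 1977)
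$$p_z(y,y')=(4\pi z)^{-d/2}\exp\Big\{-\frac{|y-y'|^2}{4z}-\frac{z(y_1+y_1')}2+\frac{z^3}{12}\Big\}.$$
Completing the square shows that, for $t>0$, the operator $m_\theta e^{-th}m_{\theta-t}^{-1}$ is convolution with a probability density. Hence
$$\|m_\theta e^{-th}f\|\le\|m_{\theta-t}f\|. \tag{A.10}$$
Separation of variables gives $\mathbf 1(h\le t)(y,y)=\tilde F(y_1-t)$, where
$$\tilde F(s)=c_d\int_0^\infty\operatorname{Ai}(s+v)^2v^{(d-1)/2}\,dv .$$
Here $c_d$ is $(2\pi)^{1-d}$ times the volume of the unit ball in $\mathbb R^{d-1}$. Since $\operatorname{Ai}(s)^2\sim(4\pi\sqrt s)^{-1}e^{-4s^{3/2}/3}$, we have $\tilde F(s)\sim F(s)$ as $s\to\infty$.

Let $0\le\chi\le1$ be smooth, with bounded derivatives, equal to $1$ for $|y|\le\varrho/2$ and supported in $\{|y|<\varrho\}$. For $y\in Q$, define the real function $k_y=\chi\,\mathbf 1(h\le0)(y,\cdot)$.

**Lemma 6.** *Uniformly for $y\in Q$, we have $\|k_y\|^2=\{1+o(1)\}F(y_1)$ and*
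$$\|\psi(y)-a(k_y)\Psi\|^2+\|a^*(k_y)\Psi\|^2\le o(1)F(y_1)+e(y),$$
*where $\int_Qe\,dy\prec\delta^2\int_QF(y_1)\,dy$.*

The proof makes quantitative the principle that an operator which lowers the energy annihilates a ground state (Bratteli and Robinson 1997, Section 5.3).

*Proof.* Put $\omega=e^{-2\tau^3/3}$, so that $\omega\ge\hbar^C$. Write $p_z=p_z(y,\cdot)$. On $Q$, each of $F(y_1)^{1/2}$, $1/m_\tau(y)$ and $\|p_\tau\|=p_{2\tau}(y,y)^{1/2}$ equals $\hbar^{o(1)}\omega$.

Put $\xi=\chi\psi$ and $b(f)=\int f\xi=a(\chi\bar f)\Psi$, so that $\|b(f)\|\le\|f\|$. By (A.9),
$$(h+A)\xi=\Theta=\Theta_0+\Theta_1,\qquad\Theta_0=-W\xi,\quad\Theta_1=[h,\chi]\psi .$$
Lemmas 2 and 5 give $\|m_\theta\Theta_0\|\prec\delta$ for $0\le\theta\le\tau$, and $\|\Theta_1\|\prec1$. The function $\Theta_1$ is supported at distance at least $\varrho/2$ from the origin.

*Step 1: imaginary time.* Duhamel's formula gives
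$$\xi-e^{-\tau A}e^{-\tau h}\xi=\int_0^\tau e^{-tA}e^{-th}\Theta\,dt,$$
and $\|e^{-tA}\|\le2$. By (A.10), $\|m_\tau e^{-th}\Theta_0\|\le\|m_{\tau-t}\Theta_0\|\prec\delta$. The contribution of $\Theta_1$ on $Q$ is negligible, by the Gaussian decay of $p_t$. Hence
$$\int_Q\|\psi(y)-e^{-\tau A}b(p_\tau)\|^2\,dy\prec\delta^2\omega^2. \tag{A.11}$$

*Step 2: real time.* Let $z=\tau+it$ with $|t|\le L^3$. Then $p_z=e^{-ith}p_\tau$. The function $|p_z|^2/\|p_\tau\|^2$ is a Gaussian density with mean $y-|z|^2e_1$ and variance $|z|^2/\tau$ in each coordinate. So $\|p_z\|_{H^1}\prec\omega$, and the $H^1$ norm of $p_z$ beyond distance $\varrho/2$ from the origin is negligible. Since
$$\frac{d}{dt}\,e^{-itA}b(p_z)=-ie^{-itA}\int p_z\Theta,$$
we obtain
$$\|b(p_z)-e^{itA}b(p_\tau)\|\prec\delta\omega. \tag{A.12}$$

Now put $b^+(f)=a^*(\chi f)\Psi$, and let $A^+\ge-\delta$ be the rescaled $H_{N+1}-E_N$. By (A.5),
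$$A^+b^+(f)=b^+(hf)+a^*([h,\chi]f)\Psi+\mathcal R^+(\chi f),$$
with $W$ in place of $w$ in $\mathcal R^+$. Only particles in $\operatorname{supp}\chi$ contribute to the sum defining $\mathcal R^+$. The Cauchy–Schwarz inequality and Lemmas 2 and 5 therefore give
$$\|\mathcal R^+(\chi f)\|^2\le\mathbb E\big[\{X(\operatorname{supp}\chi)+1\}\,\|W\chi f\|^2\big]\prec\delta^2\|f\|_{H^1}^2 .$$
Differentiating $e^{itA^+}b^+(p_z)$ yields
$$\|b^+(p_z)-e^{-itA^+}b^+(p_\tau)\|\prec\delta\omega. \tag{A.13}$$

*Step 3: spectral cutoffs.* Let $\mathsf N$ be the standard normal distribution function. Put $J_\pm(v)=\mathsf N(\pm L-L^2v)$ and $G_\pm(v)=e^{\tau v}J_\pm(v)$. Then
$$G_\pm(v)=\int e^{-itv}\hat G_\pm(t)\,dt,\qquad\hat G_\pm(t)=\frac1{2\pi z}\exp\Big(\pm\frac zL+\frac{z^2}{2L^4}\Big),\quad z=\tau+it.$$
The integral of $|\hat G_\pm|$ is $O(L^2)$, and its part over $|t|>L^3$ is negligible. Put $j_\pm=J_\pm(h)(y,\cdot)=G_\pm(h)p_\tau$. Integrating (A.12) and (A.13) against $\hat G_+$ and $\hat G_-$, respectively, gives
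$$\|b(j_+)-G_+(-A)b(p_\tau)\|+\|b^+(j_-)-G_-(A^+)b^+(p_\tau)\|\prec\delta\omega .$$
Because $A$ and $A^+$ are at least $-\delta$, the operators $G_+(-A)-e^{-\tau A}$ and $G_-(A^+)$ have norm $O(e^{-(L-1)^2/2})$. Combining this with (A.11), we get
$$\int_Q\big\{\|\psi(y)-b(j_+)\|^2+\|b^+(j_-)\|^2\big\}\,dy\prec\delta^2\omega^2 .$$

*Step 4: the sharp cutoff.* For all real $v$,
$$|J_\pm(v)-\mathbf 1(v\le0)|\le\mathbf 1(|v|\le2/L)+Ce^{-L^2/2}e^{-\tau v}.$$
Hence
$$\|j_\pm-\mathbf 1(h\le0)(y,\cdot)\|^2\le2\{\tilde F(y_1-2/L)-\tilde F(y_1+2/L)\}+Ce^{-L^2}\|p_\tau\|^2 .$$
The right-hand side is $o(F(y_1))$, because $\tau/L\to0$. Since $b$ and $b^+$ are contractions, this proves the stated inequality. Step 2 shows that $(1-\chi)j_+$ is negligible, which gives the asymptotics of $\|k_y\|$. ∎

### A.5 Proof of Theorem 1

By Lemma 4, we may assume that $B\subset\{U\le u\}$. Cover $B$ by balls of radius $\hbar^{2/3}$, centred in $B$, with bounded overlap. In the edge units of one such ball $Q$, the density of $\Lambda$ is $qF(y_1)\{1+o(1)\}$.

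Apply (A.10) with $\theta=t=1$. Every $f$ in the range of $\mathbf 1(h\le0)$ satisfies
$$\|e^{y_1}f\|\le e^{1/3}\|e^hf\|\le e^{1/3}\|f\|.$$
On $B\cap\operatorname{supp}\chi$, the first coordinate is at least $\inf_Bs-1\to\infty$. Hence $\|\mathbf 1_Bk_y\|=o(\|k_y\|)$, and Lemma 6 remains true with $k=\mathbf 1_{B^c}k_y$ in place of $k_y$.

Let $\Xi$ be any measurable function of the configuration in $B$, with $|\Xi|\le1$. Since $k$ vanishes on $B$, multiplication by $\Xi$ commutes with $a(k)$ and $a^*(k)$. The anticommutation relation gives
$$\langle a(k)\Psi,\Xi\,a(k)\Psi\rangle=\|k\|^2\,\mathbb E\,\Xi-\langle a^*(k)\Psi,\Xi\,a^*(k)\Psi\rangle .$$
We now use Lemma 6 and sum over spins and balls. The terms $e(y)$ contribute at most $\hbar^{-o(1)}\delta^2\Lambda(B^+)\to0$. Write $\Lambda'$ for the density of $\Lambda$, and return to the original units. The Cauchy–Schwarz inequality gives
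$$\int_B\ \sup_{|\Xi|\le1}\Big|\sum_{\rm spin}\langle\psi(x),\Xi\,\psi(x)\rangle-\Lambda'(x)\,\mathbb E\,\Xi\Big|\,dx\to0. \tag{A.14}$$
The choice $\Xi=1$ proves $\mathbb EX(B)-\Lambda(B)\to0$.

Relation (A.14) compares $X|_B$ with its reduced Palm version, as in Barbour and Brown (1992). Here we can conclude directly. Let $j_n$ be the Janossy densities of $X|_B$, so that the law of $X|_B$ has density $j_n/n!$ on $B^n$. Then
$$\sum_{\rm spin}\langle\psi(x),\Xi\,\psi(x)\rangle=\sum_{n\ge0}\frac1{n!}\int_{B^n}\Xi\,j_{n+1}(x,\cdot).$$
So (A.14) states that
$$\sum_{n\ge0}\frac1{n!}\|j_{n+1}-\Lambda'\otimes j_n\|_{L^1(B^{n+1})}\to0 .$$
By induction, $\|j_n-j_0\Lambda'^{\otimes n}\|_{L^1(B^n)}\to0$ for each $n$. Both $X(B)$ and the Poisson count have bounded means, so large $n$ contribute uniformly little. Normalisation then gives $j_0-e^{-\Lambda(B)}\to0$, and convergence in total variation follows. ∎

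### A.6 Proofs of the corollaries and of Theorem 2

*Proof of Corollary 1.* By Lemma 4, only the layer $\{0\le U\le u\}$ matters. Use charts in which $U$ is one coordinate. The function $g$ and the Jacobian are uniformly Hölder continuous. We may therefore replace them by their values on $\{U=0\}$, which changes $s$ by $O(\hbar^c)$ in the layer. By the coarea formula,
$$\Lambda(dx)=\{1+o(1)\}\,q\,\hbar^{-2(d-1)/3}g^{(d-1)/3}F(s)\,ds\,d\sigma. \tag{A.15}$$
As $s\to\infty$, we have $F(s+z/(2\sqrt s))/F(s)\to e^{-z}$, and the ratio is at most $e^{-z}$ for $z\ge0$. Take $B=\{s>s_\hbar+z_0/(2\sqrt{s_\hbar})\}$. By (2) and Proposition 1, the image of $\Lambda|_B$ converges weakly to $e^{-z}\,dz\,\nu(dx)$ on $\{z>z_0\}$. Also $B^+\subset\{s>s_\hbar-C\}$, so $\Lambda(B^+)\le e^{C\sqrt{s_\hbar}}=\hbar^{-o(1)}$. Theorem 1 completes the proof. ∎

*Proof of Corollary 2.* The potential $U$ is radial, by uniqueness of $\rho_H$. In the layer, $s(x)=(|x|-R)/\ell+O(\hbar^c)$. The claim follows from Lemma 4 and the void probabilities in Corollary 1. ∎

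*Proof of Corollary 3.* Put $t'=t+z/(2\sqrt t)$ and $B=\{\varphi>\varphi^*+\beta\hbar^{2/3}t'\}$. Since $\varphi$ is Lipschitz near $\Gamma$, we have $\inf_Bs\ge ct\to\infty$.

The part of $B$ in the layer lies within $O(\hbar^{1/3}L^{1/3})$ of the points $y_i$. At $y_i$, the vector $\nabla\varphi$ is a positive multiple of $\nabla V$. Let $v$ be normal coordinates on $\Gamma$ centred at $y_i$. By Taylor's formula, $B$ is given near $y_i$ by
$$s>\frac\beta{\beta_i}t'+\{1+o(1)\}\frac{v\cdot\mathsf Q_iv}{2\beta_i\hbar^{2/3}}+O(\hbar^c).$$
Integrate (A.15) over this region. Since $t\sim\{(d-1)L/4\}^{2/3}$, the points with $\beta_i<\beta$ contribute $o(1)$. Each of the others contributes
$$\{1+o(1)\}\,e^{-z}\,q\,\hbar^{-2(d-1)/3}g(y_i)^{(d-1)/3}\frac{F(t)}{2\sqrt t}\int_{\mathbb R^{d-1}}\exp\Big(-\frac{\sqrt t\,v\cdot\mathsf Q_iv}{\beta\hbar^{2/3}}\Big)\,dv .$$
By (3), $\Lambda(B)\to e^{-z}$. The same computation with $t-C$ in place of $t'$ gives $\Lambda(B^+)\le\hbar^{-o(1)}$. Theorem 1 now yields $\mathbb P\{X(B)=0\}\to\exp(-e^{-z})$. ∎

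*Proof of Theorem 2.* Measure lengths in units of $Z^{-1/3}$ and energies in units of $Z^{4/3}$. Then (4) becomes $H_N+\mu N$, with $\hbar=Z^{-1/3}$, $q=2$, $\kappa=1$ and $V=-|x|^{-1}$. Assumption 2(b) holds, and so does Assumption 1, by Lemma 3. Equation (2) becomes the equation defining $s_Z$. Proposition 1 and $U_0'(R_\lambda)=(1-\lambda)/R_\lambda^2$ give
$$R_Z\sim R_\lambda Z^{-1/3},\qquad\ell_Z\sim\Big(\frac{R_\lambda^2}{1-\lambda}\Big)^{1/3}Z^{-5/9},\qquad s_Z\sim\Big(\frac{\log Z}3\Big)^{2/3}.$$
The assertions follow from Corollaries 1 and 2. ∎
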